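\documentclass[11pt]{amsart}

\usepackage{amssymb,amsmath,amsthm}
\usepackage{enumitem}
\setenumerate{label=(\alph*), font=\normalfont}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}

\theoremstyle{definition}
\newtheorem{example}[thm]{Example}
\newtheorem{defn}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}

\numberwithin{equation}{section}

\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\bbQ}{\mathbb{Q}}
\newcommand{\bbC}{\mathbb{C}}
\newcommand{\bbP}{\mathbb{P}}
\newcommand{\bbA}{\mathbb{A}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\CH}{\operatorname{CH}}

\begin{document}

\title[Zero-cycles on cubic hypersurfaces]{Zero-cycles on cubic
hypersurfaces of dimension at least 3}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In characteristic $0$, the Chow group of zero-cycles of a smooth cubic
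curve or surface with a rational point is generated by closed points of
degree at most $3$. We show that in every higher dimension it need not be
generated even by all the closed points with solvable Galois group.
Moreover, in dimension $n$ one may need generators of degree
$2^{n-o(n)}$. In particular, there is no effectivity bound for
zero-cycles which is valid for all smooth cubic hypersurfaces with a
rational point.
\end{abstract}

\maketitle

\section{Introduction}

For a projective variety $X$ over a field $K$, the \emph{Chow group}
$\CH_0(X)$ is the free abelian group on the closed points of $X$ modulo
rational equivalence. A class is \emph{effective} if it is represented by
a sum of closed points. We call a closed point \emph{solvable} if its
residue field lies in a solvable Galois extension of $K$. All fields in
this paper have characteristic $0$, so every point of degree at most $4$
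is solvable.

One would like to describe $\CH_0(X)$ using only points of small degree.
On a smooth plane cubic with a rational point, the Riemann--Roch theorem
shows that the rational points suffice. Building on a method of
Coray~\cite{Cor76}, Colliot-Th\'el\`ene~\cite{CT20} found a counterpart
for surfaces:

\begin{thm}[Colliot-Th\'el\`ene] \label{thm:CT}
Let $X$ be a smooth cubic surface with a rational point. Then $\CH_0(X)$
is generated by closed points of degree at most $3$, and every class of
degree at least $10$ is effective.
\end{thm}

Statements of this kind do not hold for all Fano varieties.
Voisin~\cite{VoiB} has shown that there are Fano hypersurfaces for which
no effectivity bound holds over all extensions of the base field; see
also~\cite{LF26}. The obstructions there come from differential forms,
and the examples are not cubics. For cubics, there is reason to hope for
more. The secant construction removes quadratic extensions in every
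dimension, and the conjecture of Cassels and Swinnerton-Dyer predicts
that a cubic hypersurface of any dimension with a zero-cycle of degree
$1$ has a rational point.

We ask whether Theorem~\ref{thm:CT} extends to all cubic hypersurfaces,
possibly with other constants in place of $3$ and $10$. The answer is
negative. First, we determine the dimensions in which the original
statement about generators holds.

\begin{thm} \label{thm:main}
For an integer $n \ge 1$, the following are equivalent.
\begin{enumerate}
\item For every smooth cubic hypersurface $X$ of dimension $n$ with a
rational point, $\CH_0(X)$ is generated by points of degree at most $3$.
\item For every such $X$, the group $\CH_0(X)$ is generated by solvable
points.
\item $n \le 2$.
\end{enumerate}
\end{thm}

Next, we show that any constants must grow exponentially. Put
\begin{equation} \label{eq:N}
N(n) = \max \ \prod_{i} \frac{1}{2}\binom{m_i}{m_i/2} ,
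\end{equation}
where the maximum runs over the finite sequences of powers of two
$m_i \ge 4$ with $\sum_i (m_i-2) \le n+1$. The first values are in
Table~\ref{tab:N}.

\begin{thm} \label{thm:growth}
For every $n \ge 3$, there are a finitely generated extension $K$ of
$\bbC$ and a smooth cubic hypersurface $X \subset \bbP^{n+1}_K$ with a
rational point such that:
\begin{enumerate}
\item the closed points of degree less than $N(n)$ do not generate
$\CH_0(X)$, and
\item for each $d < N(n)$, some class of degree $d$ is not effective.
\end{enumerate}
Moreover, $\log_2 N(n) \ge n - \left(\log_2(n+3)\right)^2$.
\end{thm}

\begin{table}[h]
\begin{tabular}{|c|c|c|c|c|c|c|}
\hline
$n$ & 3, 4 & 5, 6 & 7, 8 & 9, 10 & 11, 12 & 13, 14 \\
\hline
$N(n)$ & 9 & 35 & 105 & 315 & 1225 & 6435 \\
\hline
\end{tabular}
\caption{Degrees needed to generate $\CH_0$}
\label{tab:N}
\end{table}

\begin{remark}
We do not decide whether a bound exists in each \emph{fixed} dimension;
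Theorem~\ref{thm:growth} only gives a lower estimate for such a bound.
Also, our hypersurfaces are not defined over $\bbC$, so we obtain nothing
about the stable rationality of complex cubics.
\end{remark}

\begin{remark} \label{rem:Coray}
For surfaces, the conjecture of Cassels and Swinnerton-Dyer was proved by
Alexeev and Schreieder~\cite{AS26}, after Coray~\cite{Cor76} and
Voisin~\cite{VoiA} had reduced it to points of degree $4$. The basic step
in Coray's reduction replaces an effective cycle $z$ by one of smaller
degree in a class $\pm z + mh$, where $h$ is cut out by a line. Our
examples carry a closed point of degree $N(n)$ whose degree cannot be
lowered by any sequence of such steps (see Corollary~\ref{cor:obs}).
For $n=5$ this degree is $35$, which is prime to $3$.
\end{remark}

\begin{remark}
Our obstruction is a homomorphism $\CH_0(X) \to \bbZ/2$. Nevertheless,
the phenomenon disappears when every finite extension of $K$ has degree a
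power of $2$. In that case each residue field is reached by a tower of
quadratic extensions, and the secant construction shows that rational
points generate $\CH_0(X)$. So the theorems cannot be proved by passing
to a Sylow $2$-subgroup of the absolute Galois group.
\end{remark}

\begin{remark}
The homomorphism is defined by intersecting with a component of a
degenerate fiber. This is a standard device; see Saito and
Sato~\cite{SS10}. Madore~\cite{Mad08} used bad reduction to find
non-trivial zero-cycles on cubic hypersurfaces. Degenerations in which
points of odd degree are confined to a few conjugate locations occur in
the examples of del Pezzo surfaces of degree $2$ with index $1$ and no
rational point; see~\cite{KM17} and Remarque~4.3 of~\cite{CT20}. Here we
combine these ideas, using cubics with many conjugate nodes whose tangent
cones are anisotropic.
\end{remark}

Exponential growth already occurs over $\bbQ(t)$, where the equations are
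easy to write down.

\begin{example} \label{ex:Q}
Let $\ell_1, \ldots, \ell_r$ be distinct primes with $r \ge 2$. Consider
the cubic $X \subset \bbP^{2r}$ over $\bbQ(t)$ given by
\[
\sum_{i=1}^r \left( x_i^3 + \ell_i y_i^3 - 3x_iy_iz
+ \frac{z^3}{\ell_i} \right) = 3t^2x_1z^2 - 2t^3z^3 .
\]
Then $X$ is smooth and has a rational point, but $\CH_0(X)$ is not
generated by points of degree less than $3^r$. This is checked at the end
of Section~\ref{sec:proofs}.
\end{example}

Section~\ref{sec:prelims} collects the facts we need about quadrics and
twisting. In Section~\ref{sec:construction}, we smooth a nodal cubic and
construct the obstruction, assuming that the tangent cone is anisotropic.
In Section~\ref{sec:obstructions}, we produce such nodal cubics from
finite group actions. These are assembled in Section~\ref{sec:proofs} to
prove Theorems~\ref{thm:main} and~\ref{thm:growth}.

\section{Preliminaries}
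\label{sec:prelims}

\subsection{Quadrics}

We rely on the following theorem (Theorem~VII.2.7 of~\cite{Lam05}).

\begin{thm}[Springer] \label{thm:Springer}
An anisotropic quadratic form remains anisotropic over every extension of
odd degree. Thus every zero-cycle on an anisotropic quadric has even
degree.
\end{thm}

The next lemma is standard.

\begin{lem} \label{lem:generic}
Let $q_1, \ldots, q_l$ be anisotropic quadratic forms over $L$, and let
$s_1, \ldots, s_l$ be indeterminates. Then
$s_1q_1 \perp \cdots \perp s_lq_l$ is anisotropic over
$L(s_1, \ldots, s_l)$. In particular, anisotropy is preserved by purely
transcendental extensions.
\end{lem}

\begin{proof}
It suffices to consider vectors with polynomial entries. Order the
monomials lexicographically. If $u_i$ is a non-zero polynomial vector,
then the leading monomial of $q_i(u_i)$ is a square, because $q_i$ does
not vanish on the leading coefficient of $u_i$. Hence the non-zero terms
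$s_iq_i(u_i)$ have distinct leading monomials and cannot cancel. The last
statement follows by iterating the case $l=1$.
\end{proof}

\subsection{Twisting}
\label{sec:twist}

We use the dictionary between equivariant maps and points on twisted
varieties, as in Duncan and Reichstein~\cite{DR15}. Let $G$ be a finite
group with a faithful complex representation $W$. Put $M = \bbC(W)$ and
$k = M^G$, so that $M/k$ is Galois with group $G$. If $Z$ is a complex
projective scheme with a $G$-action, then $Z_M$ descends along the
diagonal action to a $k$-scheme $Z'$, the \emph{twist} of $Z$. For a
subgroup $H$ of $G$, Galois descent gives
\begin{equation} \label{eq:twist}
Z'(M^H) = Z(M)^H =
\{ H\text{-equivariant rational maps } W \dasharrow Z \} .
\end{equation}
The twist of a finite orbit $G/H$ is a single point with residue field
$M^H$. If $Z \subset \bbP(V)$ is defined by a $G$-invariant form $f$ on a
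representation $V$, then $Z'$ is the hypersurface defined by $f$ on the
$k$-vector space $(V \otimes_\bbC M)^G$.

To show that the set~\eqref{eq:twist} is empty, we use the Going-Down
theorem of Koll\'ar and Szab\'o (Proposition~A.2 of~\cite{RY00}).
Applied to the origin of $W$, it reads as follows.

\begin{prop} \label{prop:down}
Let $A$ be a finite abelian group acting linearly on $W$ and acting on a
complex projective scheme $Z$. If $Z$ has no $A$-fixed point, then there
is no $A$-equivariant rational map $W \dasharrow Z$.
\end{prop}

\section{Smoothing a nodal cubic}
\label{sec:construction}

It is convenient to work with affine equations.

\begin{defn} \label{def:adm}
Let $F \in k[x_1, \ldots, x_e]$ have degree $3$, and let $c$ be its
homogeneous part of degree $3$. We call $F$ \emph{admissible} if:
\begin{enumerate}
\item the partial derivatives of $c$ have no common zero in
$\bar{k}^e \setminus \{0\}$,
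\item the common zeros of $F$ and its partial derivatives form a single
closed point $p$ of $\bbA^e_k$, and
\item putting $L = k(p)$ and viewing $p$ as an element of $L^e$, the
quadratic form $q$ defined by $F(p+u) = q(u) + c(u)$ is anisotropic over
$L$.
\end{enumerate}
We call $L$ the \emph{node field} of $F$, and $q$ its
\emph{tangent form}.
\end{defn}

Let $F$ be admissible in $n+1$ variables, with $n \ge 2$. Choose a
non-zero vector $v \in k^{n+1}$, and let $g = \frac12 \partial_v^2 F$,
where $\partial_v$ is the derivative in the direction $v$. The polynomial
$g$ has degree at most $1$ and satisfies
\begin{equation} \label{eq:g}
g(p) = q(v) \ne 0, \qquad g(x+tv) = g(x) + 3t\,c(v) .
\end{equation}
Let $K = k(t)$, and let $X \subset \bbP^{n+1}_K$ be the cubic
hypersurface with affine equation
\begin{equation} \label{eq:Phi}
\Phi(x,t) := F(x) - t^2 g(x) + 2t^3 c(v) = 0 .
\end{equation}

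\begin{prop} \label{prop:eps}
The hypersurface $X$ is smooth, and there is a homomorphism
$\epsilon \colon \CH_0(X) \to \bbZ/2$ such that:
\begin{enumerate}
\item if $P$ is a closed point with $\epsilon(P) \ne 0$, then $K(P)$ has
a place over $t=0$ whose residue field contains $L$, and
\item there is a closed point $P_0$ of degree $[L:k]$ with
$\epsilon(P_0) \ne 0$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $\cX' \subset \bbP^{n+1}_k \times \bbA^1_k$ be the family obtained by
homogenizing $\Phi$ in the variables $x$. Its generic fiber is $X$, and
its fiber $X_0$ over $t=0$ is the projective closure of $\{F=0\}$. By
Definition~\ref{def:adm}(a), $X_0$ is smooth along the hyperplane at
infinity. So $p$ is its only singular point.

First, we check that $X$ is smooth. Extend the $t$-adic absolute value to
$\bar{K}$. A singular point of $X(\bar{K})$ would specialize to a
singular point of $X_0$. It would thus have the form $\bar{p}+u$, where
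$\bar{p} \in \bar{k}^{n+1}$ lies over $p$ and $|u|<1$. Let $\bar{q}$ be
the corresponding conjugate of $q$. The vanishing of the partial
derivatives of $\Phi$ in $x$ says that
\[ \nabla \bar{q}(u) + \nabla c(u) = t^2 \nabla g . \]
Since $\bar{q}$ is a non-degenerate form over $\bar{k}$, the left side
has absolute value $|u|$. Hence $|u| \le |t|^2$. But then
$|\Phi(\bar{p}+u,t)| = |t^2 g(\bar{p})|$, which is non-zero
by~\eqref{eq:g}. This is a contradiction.

Next, we construct $\epsilon$. Let $\cX$ be the blowup of $\cX'$ at the
closed point $(p,0)$, with exceptional divisor $Y$. Since $L/k$ is
separable, the completed local ring of $\bbA^{n+1}_k \times \bbA^1_k$ at
this point is $L[[u_1, \ldots, u_{n+1},t]]$, where $u=x-p$. The initial
form of $\Phi$ is $q(u) - q(v)t^2$. Therefore
\[ Y = \{ q(u) = q(v)t^2 \} \subset \bbP^{n+1}_L , \qquad
\cO_{\cX}(-Y)|_Y \simeq \cO_Y(1) . \]
The hyperplane section $Q = Y \cap \{t=0\}$ is the anisotropic quadric
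$\{q=0\}$.

Intersection with the Cartier divisor $Y$ is a homomorphism
$\CH_1(\cX) \to \CH_0(Y)$; see Section~2.6 of~\cite{Ful98}. Write
$(Y \cdot \Gamma) \in \bbZ$ for the degree \emph{over $L$} of the image
of a $1$-cycle $\Gamma$. We claim that $(Y \cdot \Gamma)$ is even if
$\Gamma$ is an integral curve in a closed fiber of $\cX \to \bbA^1_k$.
This is clear unless $\Gamma$ lies over $t=0$. If
$\Gamma \not\subset Y$, then $\Gamma$ lies in the strict transform of
$X_0$, which meets $Y$ in $Q$. If $\Gamma \subset Y$, then its image in
$\CH_0(Y)$ is minus its intersection with the Cartier divisor $Q$ of $Y$.
In both cases, the image is represented by a zero-cycle on $Q$. The claim
now follows from Theorem~\ref{thm:Springer}.

For a zero-cycle $z$ on $X$ with closure $\bar{z}$ in $\cX$, put
\[ \epsilon(z) = (Y \cdot \bar{z}) \bmod 2 . \]
Suppose $z$ is the divisor of a rational function on a curve in $X$. On
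the closure of that curve in $\cX$, the same function has divisor
$\bar{z}$ plus a combination of curves in closed fibers. By the claim,
$\epsilon(z)=0$. Thus $\epsilon$ is defined on $\CH_0(X)$.

If $\epsilon(P) \ne 0$, then the closure of $P$ meets $Y$. A point of its
normalization lying over $Y$ is a place of $K(P)$ over $t=0$. Its residue
field contains $L$, since $Y$ is an $L$-scheme. This proves~(a).

For (b), we compute from~\eqref{eq:g} that
\[
\Phi(p+tv,t) = \bigl(t^2q(v) + t^3c(v)\bigr)
- t^2\bigl(q(v) + 3t\,c(v)\bigr) + 2t^3c(v) = 0 .
\]
Hence the automorphism $(x,t) \mapsto (x+tv,t)$ carries
$p \times \bbA^1_k \simeq \bbA^1_L$ to a closed curve in $\cX'$. Its
generic point is a closed point $P_0$ of $X$ with residue field $L(t)$.
The ideal of $(p,0)$ restricts to the ideal $(t)$ on this curve. So the
strict transform meets $Y$ in one reduced $L$-point, and
$\epsilon(P_0)=1$.
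\end{proof}

\begin{cor} \label{cor:obs}
In the situation above, put $N=[L:k]$. Assume that $N>3$ and that $c$ has
a non-trivial zero over $k$. Then $X$ has a rational point, and:
\begin{enumerate}
\item the points of degree less than $N$ do not generate $\CH_0(X)$,
\item for each $d<N$, some class of degree $d$ is not effective,
\item no effective class of the form $\pm P_0 + mh$, where $h$ is cut out
by a line, has degree less than $N$, and
\item if the Galois closure of $L/k$ is not solvable, then the solvable
points do not generate $\CH_0(X)$.
\end{enumerate}
\end{cor}

\begin{proof}
The section of $X$ at infinity is $\{c=0\}$, so $X$ has a rational point
$O$. By Proposition~\ref{prop:eps}(a), $\epsilon$ vanishes on every point
of degree less than $N$. In particular, it vanishes on $O$, on $h$, and
on every effective class of degree less than $N$. On the other hand, it
is non-zero on $P_0$, on $P_0-(N-d)O$, and on $\pm P_0+mh$. This gives
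(a), (b) and~(c).

Suppose $K(P)$ lies in a solvable Galois extension $K'/K$. The residue
field of a place of $K'$ over $t=0$ is Galois over $k$, and its group is
a quotient of the decomposition group. Under the hypothesis of (d), this
residue field cannot contain $L$. Thus $\epsilon(P)=0$, which proves~(d).
\end{proof}

The hypothesis on $c$ can always be arranged.

\begin{lem} \label{lem:point}
Let $F$ be admissible over $k$ in at least $3$ variables, with node field
$L$. There is a finitely generated regular extension $k'/k$ over which
$F$ is admissible, with node field $L \otimes_k k'$, and over which $c$
has a non-trivial zero.
\end{lem}

\begin{proof}
The projective hypersurface $C=\{c=0\}$ is smooth of positive dimension,
hence geometrically integral. Take $k'=k(C)$. Then $L \otimes_k k' = L(C)$
is a field, so only the anisotropy of $q$ needs to be checked. Projection
from a $k$-point outside $C$ exhibits $L(C)$ as a cubic extension of a
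purely transcendental extension of $L$. We conclude by
Lemma~\ref{lem:generic} and Theorem~\ref{thm:Springer}.
\end{proof}

\section{Obstructions to Isotropy}
\label{sec:obstructions}

We now look for admissible polynomials with large node fields. They will
be twists of nodal cubics with many symmetries. The tangent forms are
controlled by the following observation.

\begin{lem} \label{lem:noFixed}
Let $A$ be an elementary abelian $2$-group, and let $U$ be a complex
representation of $A$ in which no character occurs twice. If $q$ is a
non-degenerate $A$-invariant quadratic form on $U$, then $A$ has no fixed
point on the quadric $\{q=0\} \subset \bbP(U)$.
\end{lem}

\begin{proof}
The fixed points in $\bbP(U)$ are the eigenlines. The product of two
distinct characters of $A$ is non-trivial, so these lines are mutually
orthogonal. As $q$ is non-degenerate, none of them is isotropic.
\end{proof}

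\begin{defn}
A \emph{block} consists of a finite group $G$, a complex representation
$V$, and a $G$-invariant cubic form $f$ on $V$ such that:
\begin{enumerate}
\item the singular points of $\{f=0\} \subset \bbP(V)$ are ordinary
double points and form a single orbit $G/H$, and
\item at the point with stabilizer $H$, some abelian subgroup $A$ of $H$
has no fixed point on the projectivized tangent cone.
\end{enumerate}
The \emph{size} of the block is $\dim V - 1$, and its \emph{degree} is
$[G:H]$.
\end{defn}

\begin{example}[Block I]
Let $G=S_5$ permute the coordinates of $V=\bbC^5$, and let $f=e_3$, where
$e_j$ is the $j$th elementary symmetric polynomial. The partial
derivatives of $f$ are $e_2 - x_ie_1 + x_i^2$, and their sum is $3e_2$.
So at a singular point each $x_i$ equals $0$ or $e_1$. It follows that
$e_1 \ne 0$ and that exactly one coordinate is non-zero. Thus the
singular points are the five coordinate points.

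At the fifth, the tangent cone is given by the non-degenerate form
$e_2(x_1, \ldots, x_4)$. The normal Klein subgroup $A$ of $H=S_4$ acts on
these four coordinates by its regular representation, so
Lemma~\ref{lem:noFixed} applies. This is a block of size $4$ and
degree~$5$.
\end{example}

\begin{example}[Block II$_m$]
Let $m=2r \ge 4$ be a power of $2$. Let $G=S_m$ act on the hyperplane
$V = \{ \sum x_i = 0 \}$ in $\bbC^m$, and let $f = \sum x_i^3$. This is a
well-known analog of the Segre cubic. At a singular point all the $x_i^2$
are equal. So the singular points form the orbit of
\[ p = (1: \cdots :1:-1: \cdots :-1) , \]
where each sign occurs $r$ times.

Let $U \subset V$ be the subspace on which the first $r$ coordinates and
the last $r$ coordinates both sum to zero. In the affine chart $p+U$, the
tangent cone is given by the non-degenerate form
\[ u_1^2 + \cdots + u_r^2 - u_{r+1}^2 - \cdots - u_m^2 . \]
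Let $B$ be an elementary abelian group of order $r$. Let the two factors
of $A = B \times B$ act simply transitively on the first $r$ and the last
$r$ coordinates, respectively. Then $U$ is the sum of the non-trivial
characters of the first factor and those of the second, each occurring
once. By Lemma~\ref{lem:noFixed}, we have a block of size $m-2$ and
degree $\frac12\binom{m}{m/2}$.
\end{example}

\begin{example}[Block III]
Let $G$ be trivial, and let $f = x^3+x^2z$ on $V=\bbC^2$. There is one
double point, and its projectivized tangent cone is empty. This block has
size $1$ and degree $1$. It is used only to adjust the dimension.
\end{example}

Blocks can be combined so that the sizes add while the degrees multiply.

\begin{prop} \label{prop:sum}
Let $(G_i,V_i,f_i)$, for $1 \le i \le l$, be blocks with stabilizers
$H_i$, and let $e$ be the sum of their sizes. Put $G = \prod G_i$ and
$H = \prod H_i$. Then there are a finitely generated extension $k$ of
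$\bbC$, a Galois extension $M/k$ with group $G$, and an admissible
polynomial over $k$ in $e$ variables whose node field is $M^H$.
\end{prop}

\begin{proof}
Choose a faithful representation $W$ of $G$, and put
\[ M_0 = \bbC(W), \qquad k_0 = M_0^G, \qquad L_0 = M_0^H . \]
Twist each hypersurface $\{f_i=0\}$ as in Section~\ref{sec:twist}, with
$G$ acting through $G_i$. We obtain a cubic hypersurface $Z_i$ over $k_0$
with a single singular closed point $p_i$. Its residue field $L_i$ is the
fixed field of the preimage of $H_i$ in $G$. Since
$G/H = \prod G_i/H_i$, we have
\begin{equation} \label{eq:tensor}
L_1 \otimes_{k_0} \cdots \otimes_{k_0} L_l = L_0 .
\end{equation}

By Bertini's theorem, there is a hyperplane over $k_0$ which avoids $p_i$
and has smooth intersection with $Z_i$. Put this hyperplane at infinity,
and let $F_i$ be the resulting affine equation of $Z_i$. It satisfies (a)
and (b) of Definition~\ref{def:adm}. Let $q_i$ be the quadratic part of
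$F_i$ at $p_i$. Over $L_0$, the quadric $\{q_i=0\}$ is the twist of the
projectivized tangent cone $Q_i$ of the $i$th block by the extension
$M_0/L_0$. By~\eqref{eq:twist}, an $L_0$-point on it would give an
$H$-equivariant rational map $W \dasharrow Q_i$.
Proposition~\ref{prop:down} excludes this. So each $q_i$ is anisotropic
over $L_0$.

Now adjoin indeterminates $s_1, \ldots, s_l$ to $k_0$, $L_0$ and $M_0$ to
obtain $k$, $L$ and $M$. Using disjoint sets of variables
$x^{(1)}, \ldots, x^{(l)}$, define
\[ F = s_1F_1(x^{(1)}) + \cdots + s_lF_l(x^{(l)}) . \]
Condition (a) of Definition~\ref{def:adm} is inherited from the $F_i$.
For (b), suppose that $F$ and its partial derivatives vanish at a point
over $\bar{k}$. Then each $x^{(i)}$ is a critical point of $F_i$. The
critical locus of $F_i$ is finite, since by (a) its closure misses the
hyperplane at infinity. Thus the values $F_i(x^{(i)})$ are algebraic over
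$k_0$. The $s_i$ are linearly independent over $\bar{k}_0$, so all these
values are zero. Hence the locus in (b) is $p_1 \times \cdots \times p_l$.
By~\eqref{eq:tensor}, this is a single closed point with residue field
$L=M^H$. Finally, the tangent form is
$s_1q_1 \perp \cdots \perp s_lq_l$, which is anisotropic over $L$ by
Lemma~\ref{lem:generic}.
\end{proof}

\section{Dimension $n \ge 3$}
\label{sec:proofs}

Suppose we are given blocks whose sizes add up to $n+1$ and whose degrees
have product greater than $3$. Apply Proposition~\ref{prop:sum}, and then
extend the base field by Lemma~\ref{lem:point}. This extension is
regular, so it changes neither the degree of the node field nor the group
of its Galois closure. Equation~\eqref{eq:Phi} then defines a smooth
cubic hypersurface of dimension $n$ over a finitely generated extension
of $\bbC$, and Corollary~\ref{cor:obs} applies to it. It remains to
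choose the blocks.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The Riemann--Roch theorem and Theorem~\ref{thm:CT} show that (c) implies
(a), and (a) clearly implies (b). For $n \ge 3$, take Block~I together
with $n-3$ copies of Block~III. The node field has degree $5$ and its
Galois closure has group $S_5$. By Corollary~\ref{cor:obs}(d),
statement (b) fails.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:growth}]
Choose a sequence $(m_i)$ attaining the maximum in~\eqref{eq:N}. Take the
Blocks~II$_{m_i}$, and enough copies of Block~III to bring the total size
to $n+1$. The node field has degree $N(n) \ge 9$. Parts (a) and (b) now
follow from Corollary~\ref{cor:obs}.

To estimate $N(n)$, we choose a sequence greedily. Start with $e=n+1$.
While $e \ge 2$, take the largest power of two $m$ with $m-2 \le e$, and
replace $e$ by $e-(m-2)$. By maximality, the new value of $e$ is at most
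$m-1$. So if the same $m$ is taken a second time, then the process stops.
All the terms lie between $4$ and $n+3$, so there are at most
$\log_2(n+3)$ of them. At the end we have $\sum (m_i-2) \ge n$. Since
$\binom{m}{m/2} \ge 2^m/m$, we obtain
\[
N(n) \ \ge \ \prod_i \frac{2^{m_i-2}}{m_i}
\ \ge \ 2^n (n+3)^{-\log_2(n+3)} . \qedhere
\]
\end{proof}

Finally, we return to the example over $\bbQ(t)$. There an ordering takes
the place of the group action.

\begin{proof}[Verification of Example~\ref{ex:Q}]
Let $k=\bbQ$ and $F = \sum_i F_i$, where
\[ F_i = x_i^3 + \ell_iy_i^3 - 3x_iy_i + \ell_i^{-1} . \]
The cubic part $c$ of $F$ is diagonal, so Definition~\ref{def:adm}(a)
holds. The critical points of $F_i$ are the origin, where $F_i$ is
positive, and the three points $(\theta_i,\theta_i^2)$ with
$\theta_i^3 = \ell_i^{-1}$, where $F_i$ vanishes. So a critical point of
$F$ is a zero of $F$ exactly when all its components are of the second
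kind. By Kummer theory, $L=\bbQ(\theta_1, \ldots, \theta_r)$ has degree
$3^r$. Hence these $3^r$ points form a single closed point with residue
field $L$. The tangent form is
\[
q = 3\sum_{i=1}^r \left( \theta_i u_i^2 - u_iw_i
+ \theta_i^{-1}w_i^2 \right) .
\]
It is positive definite at the real embedding of $L$, so $F$ is
admissible.

Take $v$ to be the unit vector in the direction of $x_1$. Then $g=3x_1$
and $c(v)=1$, so~\eqref{eq:Phi} is the equation in the example. The form
$c$ vanishes when $x_1=1$, $x_2=-1$ and all other coordinates are zero.
Proposition~\ref{prop:eps} and Corollary~\ref{cor:obs}(a) now give the
claims.
\end{proof}

\end{document}
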